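\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Unbounded polyharmonic solutions in convex domains]{Unbounded solutions of the polyharmonic Dirichlet problem in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a bounded convex domain of $\R^n$ the solution of the Dirichlet problem for $(-\Delta)^m u=f$, with $f$ smooth and compactly supported, is known to have bounded derivatives of order $m$ if $m\le 2$ or $n=2$. We prove that this fails for every $m\ge 4$ in all sufficiently high dimensions. There are convex polytopes in which $u$ itself is unbounded, and does not even belong to $L^q$ for an exponent $q$ independent of the dimension. When $m$ is large, $q$ can be taken arbitrarily close to $2$. As a consequence, the Miranda--Agmon maximum principle and the usual bound for the Green function do not hold in convex domains.
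\end{abstract}

\maketitle

\section{Introduction}

A harmonic function which vanishes on a piece of the boundary of a convex domain has a locally bounded gradient there, because every supporting hyperplane provides a linear barrier. When $m\ge2$ there are no barriers for the problem
\begin{equation}\label{DP}
(-\Delta)^m u=f\ \text{ in }\Om,\qquad f\in C_0^\infty(\Om),\qquad u\in H^m_0(\Om),
\end{equation}
and it is much less clear what convexity should give. Kozlov and Maz'ya \cite{KM} showed that $\nabla^m u$ is bounded, for every $m$, if $\Om$ is a bounded convex domain in the plane. For the bilaplacian the restriction on the dimension was removed by Mayboroda and Maz'ya \cite{MM1}.

\begin{thrm}[\cite{MM1}]\label{T:MM}
Let $\Om\subset\R^n$, $n\ge2$, be a bounded convex domain, and let $u$ solve \eqref{DP} with $m=2$. Then $\nabla^2u\in L^\infty(\Om)$.
\end{thrm}

Kilty and Shen \cite{KS} deduced that in convex domains of any dimension the biharmonic Dirichlet problem is solvable in $L^q$ for all $1<q<\infty$, and that the Miranda--Agmon maximum principle holds. These results leave open the following problem: \emph{is $\nabla^m u$ bounded in every bounded convex domain, for all $m$ and $n$?} For $m\ge 3$ and $n\ge3$ the published pointwise estimates that we know of make no use of convexity, and are confined to low dimensions. For instance, it is proved in \cite{MM2} that if $n\le 2m+1$ the derivatives of order $\lfloor m-\frac{n-1}2\rfloor$ are bounded in every bounded domain. On the other side, the classical counterexamples for higher-order equations in Lipschitz domains, such as those in \cite{MN} and \cite{PV}, are built on re-entrant cones. We refer to \cite{BM} for a survey.

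In this paper we show that the answer is negative. Our main result, Theorem \ref{T:main}, states that for every $m\ge4$ there is $q_m<\infty$ such that, if $q>q_m$ and $n$ is large, then \eqref{DP} has a solution
\[
u\notin L^q(\Om)
\]
in some bounded convex polytope $\Om\subset\R^n$. Thus not even $u$ need be bounded. Moreover $q_m\to2$ as $m\to\infty$, so that no exponent better than the trivial one, $q=2$, works for all orders and dimensions. We do not decide the case $m=3$, and we do not determine the least dimension in which a counterexample exists.

Let us describe the mechanism informally. We look for a homogeneous solution $r^\lambda U$ in the convex cone
\begin{equation}\label{cone}
K=\Big\{(x_1,x_2,x'')\in\R\times\R\times\R^{N}\ \Big|\ |x_2|<x_1\tan\frac\kappa N,\ \ x_1>\delta|x''|\Big\},
\end{equation}
where $N=n-2$ is large. Modulo rotations in $x''$, the spherical section of $K$ is a thin two-dimensional channel, and the measure of the sphere concentrates at its narrow end. Across the channel one sees the clamped problem for $(-\p_t^2-\zeta)^m$ on an interval. For $m=2$ its eigenvalues $\zeta$ are, up to scaling, the squares of the Papkovich--Fadle roots of plane elasticity, and they have positive real part. We prove that for $m\ge4$ one of them has negative real part. This produces an exponent $\lambda$, associated with the narrow end, whose real part is negative and of the order of $n$.

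Since the problem is not self-adjoint, an approximate eigenfunction would not prove that such an exponent exists. We compute instead the limit of a normalized Fredholm determinant, show that the limit has a branch point, and conclude that zeros of the determinants accumulate there. This principle goes back to Yang and Lee \cite{YL}, and a related one was used by Sj\"ostrand \cite{Sj} to produce resonances. Eigenvalues attached to an endpoint are familiar from Schr\"odinger operators with complex potentials, see \cite{Al}. For the description of conical singularities by operator pencils we refer to \cite{KMR}, and for the standard properties of traces and determinants to \cite{Si}.

The plan of the paper is the following. Section \ref{S:1d} deals with the problem on an interval. In Section \ref{S:cone} we construct the homogeneous solutions in \eqref{cone}, and in Section \ref{S:poly} we pass to bounded polytopes and prove the main result. Section \ref{S:app} contains the consequences for the Green function and the maximum principle.

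\section{The clamped problem on an interval}\label{S:1d}

This section contains the only part of the proof in which the value of $m$ matters. Functions are complex valued, and elements of $H^m_0$ are always extended by zero.

\begin{dfn}
We denote by $\Sigma_m$ the set of $\zeta\in\C$ for which $(-\p_t^2-\zeta)^mU=0$ in $(-1,1)$ has a nonzero solution $U\in H^m_0(-1,1)$.
\end{dfn}

The problem is coercive for $\zeta\le0$. Hence $\Sigma_m$ does not meet $(-\infty,0]$ and, by the analytic Fredholm theorem, it has no accumulation point in $\C$. It is also invariant under conjugation.

\begin{thrm}\label{T:1d}
For every $m\ge4$ the set $\Sigma_m\cap\{\Re\zeta<0\}$ is finite and nonempty. Consequently
\[
\phi_m:=\max\{\arg\zeta\mid\zeta\in\Sigma_m\}\in\Big(\frac\pi2,\pi\Big).
\]
Furthermore, $\phi_m\to\pi$ as $m\to\infty$.
\end{thrm}

We prepare the proof with two lemmas. Throughout the section $p=m-1$. Let $L_j$ be the Laguerre polynomials. They are orthonormal for $e^{-t}dt$ on $(0,\infty)$, and $\sum_j L_j(t)w^j=(1-w)^{-1}e^{-tw/(1-w)}$. We define polynomials $\ell_j$ by
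\begin{equation}\label{gen}
e^{-zw/(1-w)}=\sum_{j\ge0}\ell_j(z)w^j,\qquad \ell_j=0\ \text{ for }j<0,
\end{equation}
and we set
\[
H(z)=\big(\ell_{p-i-j}(z)\big)_{i,j=0}^p,\qquad F_m(z)=\det\Big(\int_0^zL_i(t)L_j(t)e^{-t}dt\Big)_{i,j=0}^p .
\]

\begin{lemma}\label{L:det}
For $\Re z>0$, one has $-z^2/16\in\Sigma_m$ if and only if $F_m(z)=0$. Moreover,
\begin{equation}\label{FH}
F_m(z)=\det\big(I-e^{-z}H(z)^2\big),\qquad \|e^{-z}H(z)^2\|\le25^m e^{|z|/2-\Re z}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s=z/4$, and translate the interval to $(0,2)$. The map $U\mapsto g=(\p_t-s)^mU=e^{st}\p_t^m(e^{-st}U)$ is a bijection from $H^m_0(0,2)$ onto the set of $g\in L^2(0,2)$ such that $\int_0^2g\,t^ke^{-st}dt=0$ for $0\le k\le p$. The equation $(\p_t^2-s^2)^mU=0$ means that $g=e^{-st}Q$ with $Q$ a polynomial of degree at most $p$. Thus $-s^2\in\Sigma_m$ exactly when the bilinear form $\int_0^2Q_1Q_2e^{-2st}dt$ is degenerate on such polynomials. In the basis $L_j(2st)$ this is the condition $F_m(z)=0$.

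The generating functions give $L_i(z+t)=\sum_k\ell_{i-k}(z)L_k(t)$. Writing $\int_0^z=\int_0^\infty-\int_z^{z+\infty}$, we see that the matrix defining $F_m$ equals $I-e^{-z}TT^{t}$, where $T=(\ell_{i-k})_{i,k=0}^p$. The symmetric matrix $H$ is obtained by reversing the order of the rows of $T$, so $H^2$ is similar to $TT^t$. Finally, Cauchy's estimate on $|w|=1/5$ yields $|\ell_j(z)|\le5^je^{|z|/4}$, whence $\|H\|=\|T\|\le5^me^{|z|/4}$.
\end{proof}

Differentiating \eqref{gen} in $w$, we find that the monic polynomials $\pi_j=(-1)^jj!\,\ell_j$ satisfy
\begin{equation}\label{rec}
\pi_0=1,\qquad\pi_1=z,\qquad\pi_{j+1}=(z-2j)\pi_j-j(j-1)\pi_{j-1}.
\end{equation}
Hence $\pi_j$ is the characteristic polynomial of the leading $j\times j$ block of the real symmetric tridiagonal matrix with entries $J_{kk}=2k$ and $J_{k,k+1}=\sqrt{k(k+1)}$, $k\ge0$. Let $z_1\le\dots\le z_p$ be the zeros of $\pi_p$. By Gershgorin's theorem they lie in $[0,4p]$, and by taking the trace their mean is $p-1$. For $j\le p$ the $j$-th block has its spectrum in $[0,z_p]$, and $\pi_{j-1}/\pi_j$ is a diagonal entry of its resolvent. Therefore
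\begin{equation}\label{ratio}
\Big|\frac{\ell_{j-1}(z)}{\ell_j(z)}\Big|\le\frac{p}{\dist(z,[0,z_p])},\qquad1\le j\le p.
\end{equation}
For $\Im z>0$ we put
\[
\Phi(z)=\frac z2-\sum_{j=1}^p\log(z-z_j)+\log p!,\qquad\text{so that}\qquad e^{\Phi(z)}=(-1)^p\frac{e^{z/2}}{\ell_p(z)}.
\]
If $\Im z\ge b>0$, each number $-1/(z-z_j)$ lies in the closed disc of center $i/(2b)$ and radius $1/(2b)$. It follows that
\begin{equation}\label{disc}
\Big|\Phi'(z)-\frac12-\frac{ip}{2b}\Big|\le\frac p{2b}\qquad\text{for }\Im z\ge b.
\end{equation}

\begin{lemma}\label{L:rouche}
Suppose that $z_0\in\C$ satisfies
\[
\Im z_0\ge\tfrac{12}5p+1,\qquad\dist(z_0,[0,z_p])\ge3p+1,\qquad\dist(\Phi(z_0),i\pi\mathbb Z)\le\tfrac1{10}.
\]
Then $F_m$ has a zero in the disc $|z-z_0|<1$.
\end{lemma}

\begin{proof}
By \eqref{disc} with $b=12p/5$, for $|z-z_0|\le1$ the derivative $\Phi'$ takes values in a convex set whose distance from the origin is $\frac{13}{24}-\frac5{24}=\frac13$. Thus $|\Phi(z)-\Phi(z')|\ge|z-z'|/3$ there, and $\Phi$ maps $\{|z-z_0|<1\}$ conformally onto a set containing the open disc of radius $1/3$ about $\Phi(z_0)$. Let $i\pi k$ be the point of $i\pi\mathbb Z$ closest to $\Phi(z_0)$. Since $\frac1{10}+\log\frac54<\frac13$, we may regard $z$ as a holomorphic function of
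\[
y=e^{\Phi(z)-i\pi k}=\pm\frac{e^{z/2}}{\ell_p(z)},\qquad|y-1|\le\frac15 .
\]
By \eqref{ratio}, the $(i,j)$ entry of $H/\ell_p$ has modulus at most $3^{-i-j}$. Hence
\[
\frac H{\ell_p}=\begin{pmatrix}1&v^t\\ v&H_1\end{pmatrix},\qquad|v|^2\le\frac18,\qquad\|H_1\|\le\frac18,
\]
and $\det(y-H/\ell_p)=\det(y-H_1)\,\big(y-1-v^t(y-H_1)^{-1}v\big)$. For $|y-1|\le1/5$ we have
\[
|v^t(y-H_1)^{-1}v|\le\frac{1/8}{4/5-1/8}=\frac5{27}<\frac15 .
\]
By Rouch\'e's theorem the determinant vanishes for some $y$ in this disc. At the corresponding $z$ one of the numbers $\pm e^{z/2}$ is an eigenvalue of $H$, and $F_m(z)=0$ by \eqref{FH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1d}]
By Lemma \ref{L:det}, the points of $\Sigma_m$ with negative real part correspond to the zeros of the entire function $F_m$ in the sector $|\arg z|<\pi/4$. By \eqref{FH} these zeros form a bounded set, so they are finite in number. To prove that there is at least one, it suffices to find $z_0$ as in Lemma \ref{L:rouche} with
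\begin{equation}\label{margin}
\Re z_0-\Im z_0\ge\tfrac32>\sqrt2 .
\end{equation}

\emph{The cases $p=3,4,5$.} We take $z_0$ from the following table. The third column is computed exactly from \eqref{rec}. The last one is $z_0/2-\log(\pi_p(z_0)/p!)$, reduced modulo $i\pi$ and rounded to three decimals.
\[
\begin{array}{c|c|c|c}
p&z_0&\pi_p(z_0)&\Phi(z_0)\bmod i\pi\\ \hline
3&13+11i&-2732+2596\,i&\phantom{-}0.057-0.023\,i\\
4&17+12i&-111455+28608\,i&\phantom{-}0.025-0.032\,i\\
5&21+13i&-4314524-945932\,i&-0.013+0.001\,i
\end{array}
\]
The values of $\pi_1,\dots,\pi_p$ at $3p-4$ are, respectively, $(5,15,5)$, $(8,48,176,64)$ and $(11,99,671,2761,231)$. They are all positive, so $z_p<3p-4$ by Sylvester's criterion. Hence $\dist(z_0,[0,z_p])^2$ is at least $185$, $225$ and $269$ in the three cases. The hypotheses of Lemma \ref{L:rouche} and \eqref{margin} are thus satisfied.

\emph{The case $p\ge6$.} Let $b=4.6\,p$. The function $t\mapsto\log|b-t+ib|$ is convex on $[0,b]$. By Jensen's inequality,
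\[
\sum_j\log\big|b+\tfrac32+ib-z_j\big|\ge\sum_j\log|b-z_j+ib|\ge p\log|b-p+ib|\ge p\log(5.84\,p).
\]
Since $p!\le e\sqrt p\,(p/e)^p$ and $\log5.84>1.76$, we obtain
\[
\Re\Phi\big(b+\tfrac32+ib\big)\le-0.46\,p+1.75+\tfrac12\log p<0 .
\]
As $\Re\Phi(a+ib)\to\infty$ when $a\to+\infty$, there is $a>b+\frac32$ with $\Re\Phi(a+ib)=0$. We now solve $\dot z=-i/\Phi'(z)$, $z(0)=a+ib$, so that $\Phi(z(t))=\Phi(z(0))-it$. As long as $\Im z\ge3p$, \eqref{disc} gives $|\Phi'-\frac12-\frac i6|\le\frac16$, which is equivalent to
\[
\big|\dot z+\tfrac23+2i\big|\le\tfrac23 .
\]
Then $\Re z-\Im z$ increases, while $\Im z$ decreases at a rate not exceeding $8/3$. Because $b-8\pi/3\ge3p+1$, the solution exists for $0\le t\le\pi$ and satisfies there both $\Im z\ge3p+1$ and \eqref{margin}. For some $t$ in this interval $\Phi(z(t))\in i\pi\mathbb Z$, and we take $z_0=z(t)$.

\emph{The limit $m\to\infty$.} If $\phi_m\not\to\pi$, then along a subsequence $F_m$ has no zeros in a fixed sector $|\arg z|<\eta$. The functions $g_m(\sigma)=m^{-2}\log|F_m(m\sigma)|$ are harmonic in this sector. By \eqref{FH} they are locally uniformly bounded from above, and they tend to $0$ for real $\sigma\ge8$. By Harnack's inequality a further subsequence converges to a harmonic function, which by analyticity vanishes on all of $(0,\infty)$. On the other hand, $L_j$ has leading coefficient $\pm1/j!$, so Hadamard's inequality gives for $z>0$
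\[
F_m(z)=\det\Big(\int_0^z\frac{t^{i+j}}{i!\,j!}e^{-t}dt\Big)_{i,j=0}^p\le\prod_{j=0}^p\frac{z^{2j+1}}{j!^2}.
\]
By Stirling's formula $\limsup g_m(\sigma)\le\log\sigma+\frac32$, which is negative for small $\sigma>0$. This contradiction completes the proof.
\end{proof}

\section{Homogeneous solutions in convex cones}\label{S:cone}

We now turn the eigenvalue found in Theorem \ref{T:1d} into a singular exponent for the cone \eqref{cone}. Note that $K$ is convex, being the cone over the product of an interval and a ball.

\begin{thrm}\label{T:cone}
Let $m\ge4$ and $0<\gamma<\frac12(1-\sin\phi_m)$. There exist $\kappa,\delta>0$ such that, for all sufficiently large $n$, one can find $\lambda\in\C$ and a nonzero $U\in H^m_0(K\cap S^{n-1})$ with
\begin{equation}\label{range}
\Delta^m\big(|x|^\lambda U(x/|x|)\big)=0\ \text{ in }K,\qquad m-\frac n2<\Re\lambda<-\gamma n .
\end{equation}
\end{thrm}

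We first fix the parameters and reduce the problem to two variables. The theorem will then follow from three lemmas. We write $N=n-2$, $\ve=1/N$ and $\phi=\phi_m$. In this section $N$ is large, and all constants are independent of $N$.

\subsection*{Choice of the parameters}
Take $\zeta_*\in\Sigma_m$ with $\arg\zeta_*=\phi$, and define $h_0>0$ by $h_0^2=2|\zeta_*|/|\cos\phi|$. Then
\[
\frac14+\frac{\zeta_*}{h_0^2}=\Big(\frac{\sin\phi-i\cos\phi}2\Big)^2 .
\]
Let $W(\theta)=1/(4\cos^2\theta)$. We can fix $\theta_0>0$ so small that, with $W_0=W(\theta_0)$, the point $E_*=W_0+\zeta_*/h_0^2$ satisfies $\Re\sqrt{E_*}<\frac12-\gamma$. We set
\[
\delta=\tan\theta_0,\qquad\kappa=h_0/\sin\theta_0,\qquad h(\theta)=\kappa\sin\theta .
\]
Let $D$ be an open disc centered at $E_*$, so small that $\overline D$ lies in the upper half-plane, contains no other point of $W_0+h_0^{-2}\Sigma_m$, and satisfies
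\begin{equation}\label{D}
0<\Re\sqrt E<\tfrac12-\gamma\qquad\text{for }E\in\overline D.
\end{equation}
We will also use the half-disc $D_-=\{E\in D\mid\arg(E-W_0)>\phi\}$. It contains $E_*-\tau$ for all small $\tau>0$.

\subsection*{Reduction to two variables}
Let $B^2=-\Delta_{S^{n-1}}+N^2/4$. In polar coordinates,
\begin{equation}\label{pencil}
(-\Delta)^m(r^\lambda U)=r^{\lambda-2m}\mathcal P(\lambda)U,\qquad\mathcal P(\lambda)=\prod_{j=0}^{m-1}\Big(B^2-\big(\lambda-2j+\tfrac N2\big)^2\Big).
\end{equation}
If $\lambda=N(\sqrt E-\frac12)$ and $A=\ve^2B^2$, then $\ve^{2m}\mathcal P(\lambda)=Q_\ve(A,E)$, where
\[
Q_\ve(\tau,E)=\prod_{j=0}^{m-1}\big(\tau-(\sqrt E-2j\ve)^2\big).
\]
We fix $M\geq1$ such that
\begin{equation}\label{garding}
\Re Q_\ve(\tau,E)+M\ge\tfrac12(1+\tau)^m\qquad\text{for }\tau\ge0,\ E\in\overline D,\ 0\le\ve\le1 .
\end{equation}

We consider functions $U$ which are invariant under the action of $O(N)$ on $x''$. Writing
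\[
(x_1,x_2,|x''|)=(\sin\theta\cos\varphi,\ \sin\theta\sin\varphi,\ \cos\theta),
\]
we regard them as functions on the hemisphere $S^2_+=\{\theta<\pi/2\}$, which we endow with the measure $\mu$ equal to $\ve^{-2}$ times the area. Up to a constant factor, the map $U\mapsto v=(\cos\theta)^{(N-1)/2}U$ is unitary onto $L^2(S_+^2,\mu)$. It transforms $A$ into the Friedrichs realization of
\begin{equation}\label{A}
-\ve^2\Delta_{S^2}+\tfrac14\ve^2+(1-\ve)(1-3\ve)W(\theta),
\end{equation}
which we still call $A$. The set $K\cap S^{n-1}$ becomes
\[
\omega=\{|\varphi|<\kappa\ve,\ \tan\theta\cos\varphi>\delta\},\qquad\mu(\omega)\le C/\ve .
\]
Let $V$ be the image of the invariant functions in $H^m_0(K\cap S^{n-1})$, with the norm $\|v\|_V=\|(1+A)^{m/2}v\|_{L^2(\mu)}$. We denote by $\|\cdot\|_*$ the norm of the dual $V^*$, and by $\langle\cdot,\cdot\rangle$ the \emph{bilinear} pairing extending $\int vw\,d\mu$. The symmetric form $\langle Q_\ve(A,E)v,w\rangle$ defines a uniformly bounded holomorphic family
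\[
P=P(E):V\to V^*,\qquad E\in D.
\]
By \eqref{garding} and the spectral theorem, $P+M$ is invertible and its inverse has norm at most $2$. If $P(E)v=0$, then averaging test functions over $O(N)$ shows that $\mathcal P(\lambda)U=0$ in $K\cap S^{n-1}$. In view of \eqref{D}, it is enough to prove that for all large $N$ the operator $P(E)$ has a nontrivial kernel for some $E\in D$.

\subsection*{The model operators}
The end of $\omega$ is the curve $\theta=\theta_0+\beta(\varphi)$, where $\beta(\varphi)=\arctan(\delta/\cos\varphi)-\theta_0=O(\varphi^2)$. For $\vt\in[\theta_0,\pi/2)$ we introduce coordinates $(s,t)$ by
\begin{equation}\label{chart}
\theta=\vt+\ve s+\beta(\varphi),\qquad\varphi=\ve t/\sin\vt .
\end{equation}
In these coordinates $\omega$ is locally given by $|t|<h(\vt)$, $s>(\theta_0-\vt)/\ve$. For $|s|\le C\ve^{-1/2}$ and $|t|\le C$ we have
\begin{equation}\label{frozen}
A=-\p_s^2-\p_t^2+W(\vt)+O(\sqrt\ve),\qquad d\mu=(1+O(\sqrt\ve))\,ds\,dt .
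\end{equation}
The first error is a second-order operator whose coefficients are $O(\sqrt\ve)$ in every $C^k$ norm. The second is also small in every $C^k$ norm, and both are uniform for $\vt$ in compact subsets of $[\theta_0,\pi/2)$.

Fix any $\theta_2<\pi/2$. On $\{\theta<\theta_2\}$ the norm $\|v\|_V$ controls the $L^2(\mu)$ norms of $\ve^k\nabla^kv$ for $k\le m$. Indeed, it controls the $L^2(\mu)$ norms of $v$ and $g=A^{\lfloor m/2\rfloor}v$, and also that of $\ve\nabla g$ if $m$ is odd, and we can apply interior elliptic estimates to the zero extension of $v$. In particular, for functions supported in the region where \eqref{frozen} holds, $\|\cdot\|_V$ is uniformly equivalent to the $H^m$ norm in the variables $(s,t)$.

We are thus led to the operators
\[
P_\vt(E)=(-\p_s^2-\p_t^2+W(\vt)-E)^m\quad\text{on }H^m_0(S_\vt),\qquad S_\vt=\R\times(-h(\vt),h(\vt)),
\]
and to their Fourier transforms in $s$,
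\[
P_{\vt,\xi}(E)=(-\p_t^2+\xi^2+W(\vt)-E)^m\quad\text{on }H^m_0(-h(\vt),h(\vt)).
\]
On the last space we use the norm $\|(1-\p_t^2+\xi^2+W(\vt))^{m/2}\,\cdot\,\|_{L^2(\R)}$. By \eqref{garding}, $P_\vt+M$ and $P_{\vt,\xi}+M$ are uniformly coercive, and so is $P_{\vt,\xi}$ when $\xi^2+W(\vt)$ is large. By scaling, $P_{\vt,\xi}(E)$ fails to be invertible exactly when
\begin{equation}\label{fiber}
E\in W(\vt)+\xi^2+h(\vt)^{-2}\Sigma_m .
\end{equation}
Now $W$ is strictly increasing, and moving a point of the upper half-plane to the left increases its argument. The maximality of $\phi$ therefore gives:
\begin{equation}\label{corner}
\begin{aligned}
&P_{\vt,\xi}(E)\text{ is invertible for all }(\vt,\xi)\text{ if }E\in D_-,\\
&P_{\vt,\xi}(E_*)\text{ is invertible for all }(\vt,\xi)\ne(\theta_0,0).
\end{aligned}
\end{equation}
By continuity and compactness, for each $E\in D_-$ the inverses of $P_{\vt,\xi}(E)$, and hence those of $P_\vt(E)$, are uniformly bounded.

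\begin{lemma}\label{L:inv}
There is a discrete subset $Z$ of $D_-$ such that, for each $E\in D_-\setminus Z$, the operator $P(E)$ is invertible for all large $N$, and $\|P(E)^{-1}\|\le C(E)$.
\end{lemma}

\begin{proof}
Let $P_+(E)$ be the operator $P_{\theta_0}(E)$ acting on $H_0^m$ of the half-strip $S_{\theta_0}\cap\{s>0\}$. We let $E$ vary in the connected sector $\phi<\arg(E-W_0)<2\pi-\phi$, where $P_{\theta_0}(E)$ is invertible by the argument above. We split $v$ with a cutoff in $s$, and apply G\aa rding's inequality to the part supported in $\{s<2\}$ and the inverse of $P_{\theta_0}(E)$ to the part supported in $\{s>1\}$. This gives
\[
\|v\|_{H^m}\le C\|P_+(E)v\|_{H^{-m}}+C\|v\|_{H^{m-1}(\{s<2\})}.
\]
Thus $P_+(E)$ is semi-Fredholm throughout the sector. It is coercive for real $E<W_0$, so its index is zero, and by the analytic Fredholm theorem it is invertible outside a discrete set. Let $Z$ be the part of this set in $D_-$, and fix $E\in D_-\setminus Z$.

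Choose $\theta_1\in(\theta_0,\pi/2)$ with $W(\theta_1)\ge8M$. If $v\in V$ is supported in $\{\theta\ge\theta_1\}$, then \eqref{A} yields $\|v\|_V^2\ge\langle Av,\bar v\rangle\ge4M\|v\|_{L^2(\mu)}^2$. By \eqref{garding} we get $\Re\langle Pv,\bar v\rangle\ge\frac14\|v\|_V^2$, and so
\begin{equation}\label{lower}
\|v\|_V\le C\|Pv\|_* .
\end{equation}

We next take real functions $\chi_0(\theta),\dots,\chi_k(\theta)$ with $\sum\chi_j^2=1$ on $\omega$, whose supports have bounded overlap and whose derivatives of order $l$ are $O(\ve^{-l/2})$. We require that $\chi_k$ be supported in $\{\theta\ge\theta_1\}$ and equal to $1$ for $\theta\ge\theta_1+\sqrt\ve$, that each of the others be supported in an interval of length $O(\sqrt\ve)$, and that $\chi_0=1$ for $\theta_0\le\theta\le\theta_0+\sqrt\ve$.

For every $v\in V$, the estimate \eqref{lower} holds with $\chi_jv$ in place of $v$. For $j=k$ we have just seen this. For $0<j<k$ it follows from \eqref{frozen} and the uniform invertibility of $P_\vt(E)$, and for $j=0$ from \eqref{frozen} and the invertibility of $P_+(E)$. In the coordinates \eqref{chart} the derivatives of the $\chi_j$ are $O(\sqrt\ve)$, and they are supported away from $\theta=\pi/2$. By Leibniz's rule we conclude that
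\[
\|v\|_V^2\le C\sum_j\|\chi_jv\|_V^2\le C\sum_j\|P(\chi_jv)\|_*^2\le C\|Pv\|_*^2+C\ve\|v\|_V^2 .
\]
Hence \eqref{lower} holds on all of $V$ when $\ve$ is small. Since $P$ coincides with its transpose, it is invertible.
\end{proof}

\subsection*{The determinant}
For $X\in\omega$ let $\delta_X\in V^*$ be the evaluation at $X$. The potential in \eqref{A} is nonnegative, so the heat kernel of $A$ is dominated by that of $-\ve^2\Delta_{S^2}$ on the whole sphere. The same then holds for the kernels of $(1+A)^{-m}$ and $(1-\ve^2\Delta_{S^2})^{-m}$. Taking the kernels with respect to $\mu$, we find
\begin{equation}\label{delta}
\|\delta_X\|_*^2\le(1+A)^{-m}(X,X)\le\frac{\ve^2}{4\pi}\sum_{l\ge0}\frac{2l+1}{(1+\ve^2l(l+1))^m}\le C .
\end{equation}
The square of the Hilbert--Schmidt norm of the embedding $V\subset L^2(\omega,\mu)$ is therefore $\int_\omega\|\delta_X\|_*^2d\mu\le C/\ve$. It follows that every bounded operator $R:V^*\to V$ is of trace class on $L^2(\omega,\mu)$, and that its trace norm and trace satisfy
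\begin{equation}\label{trace}
\|R\|_1\le\frac C\ve\|R\|_{V^*\to V},\qquad\Tr R=\int_\omega\langle R\delta_X,\delta_X\rangle\,d\mu(X).
\end{equation}
We can thus define the holomorphic function
\[
d_\ve(E)=\det\big(I-M(P(E)+M)^{-1}\big),\qquad E\in D,
\]
which vanishes exactly where $P(E)$ has a nontrivial kernel. Where $P$ is invertible we have, with a prime denoting $\p_E$,
\begin{equation}\label{logder}
\frac1{d_\ve}=\det(I+MP^{-1}),\qquad\frac{d_\ve'}{d_\ve}=M\Tr\big(P^{-1}P'(P+M)^{-1}\big).
\end{equation}
We define $d_{\vt,\xi}(E)$ in the same way, with $P_{\vt,\xi}$ in place of $P$. It depends continuously on $(\vt,\xi)$, and its zeros are given by \eqref{fiber}. For these one-dimensional operators \eqref{trace} holds with $C/\ve$ replaced by
\begin{equation}\label{xi}
C\int_\R(1+\xi^2+\tau^2)^{-m}d\tau\le\frac C{1+\xi^2}.
\end{equation}

\begin{lemma}\label{L:limit}
For every $E\in D_-\setminus Z$,
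\[
\lim_{N\to\infty}\ve\,\frac{d_\ve'(E)}{d_\ve(E)}=\mathcal F(E):=\frac1{2\pi}\int_{\theta_0}^{\pi/2}\!\!\int_\R\frac{d_{\vt,\xi}'(E)}{d_{\vt,\xi}(E)}\,d\xi\,d\vt .
\]
\end{lemma}

\begin{proof}
Let $X=X(\vt,t)$ be the point with coordinates $(0,t)$ in \eqref{chart}. This parametrizes $\omega$, and $\ve\,d\mu=(\sin\theta/\sin\vt)\,d\vt\,dt$. By \eqref{trace}, \eqref{logder} and the symmetry of $P$,
\begin{equation}\label{diag}
\ve\,\frac{d_\ve'}{d_\ve}=M\int_\omega\big\langle P'(P+M)^{-1}\delta_X,\,P^{-1}\delta_X\big\rangle\,\ve\,d\mu(X).
\end{equation}
The integrand is uniformly bounded, by Lemma \ref{L:inv} and \eqref{delta}.

Fix $\vt\in(\theta_0,\pi/2)$ and $|t|<h(\vt)$, and let $g=P_\vt^{-1}\delta_{(0,t)}\in H^m_0(S_\vt)$. When $\ve$ is small, a given $\psi\in C_0^\infty(S_\vt)$ can be regarded as an element of $V$ by means of \eqref{chart}. From Lemma \ref{L:inv} and \eqref{frozen} we obtain
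\[
\limsup_{N\to\infty}\|P^{-1}\delta_X-\psi\|_V\le C\limsup_{N\to\infty}\|\delta_X-P\psi\|_*\le C\|g-\psi\|_{H^m},
\]
with $C$ independent of $\psi$. The same argument applies to $P+M$. Since $C_0^\infty(S_\vt)$ is dense in $H^m_0(S_\vt)$, another use of \eqref{frozen} shows that the integrand in \eqref{diag} converges to
\[
\big\langle P_\vt'(P_\vt+M)^{-1}\delta_{(0,t)},\,P_\vt^{-1}\delta_{(0,t)}\big\rangle=\frac1{2\pi}\int_\R\big\langle P_{\vt,\xi}^{-1}P_{\vt,\xi}'(P_{\vt,\xi}+M)^{-1}\delta_t,\,\delta_t\big\rangle\,d\xi .
\]
The lemma follows by dominated convergence, after integrating in $t$ with the one-dimensional versions of \eqref{trace} and \eqref{logder}.
\end{proof}

\begin{lemma}\label{L:branch}
The function $\mathcal F$ is holomorphic in $D_-$, and $|\mathcal F'(E_*-\tau)|\to\infty$ as $\tau\to0^+$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{corner} and \eqref{xi}. For the second, put $e(\vt)=W(\vt)+\zeta_*/h(\vt)^2$. Then $e(\theta_0)=E_*$ and, since $\Re\zeta_*<0$,
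\begin{equation}\label{eprime}
\Re e'=W'-2h'h^{-3}\Re\zeta_*>0 .
\end{equation}
By the choice of $D$, the only zero of $d_{\theta_0,0}$ in $\overline D$ is $E_*$. Let $\nu\ge1$ be its order. If $\eta$ is small and $(\vt,\xi)\in\mathcal R=[\theta_0,\theta_0+\eta]\times[-\eta,\eta]$, then by \eqref{fiber} the only zero of $d_{\vt,\xi}$ in $\overline D$ is $e(\vt)+\xi^2$, and by Rouch\'e's theorem its order is again $\nu$. Hence
\[
\frac{d_{\vt,\xi}'(E)}{d_{\vt,\xi}(E)}-\frac\nu{E-e(\vt)-\xi^2}
\]
is holomorphic in $D$. It is uniformly bounded on $\p D$, and therefore in $D$.

For $(\vt,\xi)\notin\mathcal R$ the inverses of $P_{\vt,\xi}(E_*)$ are uniformly bounded, by \eqref{corner} and the coercivity for large $\xi^2+W(\vt)$. The same is then true for all $E$ in a fixed neighborhood of $E_*$, where $d_{\vt,\xi}'/d_{\vt,\xi}$ is holomorphic and bounded by \eqref{xi}. Consequently, as $\tau\to0^+$,
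\[
\mathcal F'(E_*-\tau)=-\frac\nu{2\pi}\iint_{\mathcal R}\frac{d\vt\,d\xi}{(\tau+e(\vt)-e(\theta_0)+\xi^2)^2}+O(1).
\]
We substitute $\vt=\theta_0+\tau a$ and $\xi=\sqrt\tau\,b$. Thanks to \eqref{eprime} we can use dominated convergence, and we find
\[
\lim_{\tau\to0^+}\sqrt\tau\,\mathcal F'(E_*-\tau)=-\frac\nu{2\pi}\int_\R\int_0^\infty\frac{da\,db}{(1+e'(\theta_0)a+b^2)^2}=-\frac\nu{2e'(\theta_0)}\ne0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cone}]
We have to show that $d_\ve$ vanishes somewhere in $D$ for all large $N$. Suppose that this fails along a sequence $N\to\infty$. The functions $\ve\log|d_\ve|$ are then harmonic in $D$. They are uniformly bounded from above, by \eqref{trace} and the inequality $|\det(I+R)|\le e^{\|R\|_1}$. At a fixed point of $D_-\setminus Z$ they are also bounded from below, by Lemma \ref{L:inv} and the first identity in \eqref{logder}.

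By Harnack's inequality these functions, and hence their gradients, are locally uniformly bounded in $D$. So a subsequence of $\ve\,d_\ve'/d_\ve$ converges to a function holomorphic in all of $D$. By Lemma \ref{L:limit} and continuity, the limit coincides with $\mathcal F$ in $D_-$. Its derivative is bounded near $E_*$, in contradiction with Lemma \ref{L:branch}.
\end{proof}

\section{Bounded convex polytopes}\label{S:poly}

We can now answer the question raised in the introduction. For $m\ge4$ we set
\[
q_m=\frac2{1-\sin\phi_m}.
\]
By Theorem \ref{T:1d} we have $2<q_m<\infty$, and $q_m\to2$ as $m\to\infty$.

\begin{thrm}\label{T:main}
Let $m\ge4$ and $q_m<q<\infty$. There is $n_0=n_0(m,q)$ such that for every $n\ge n_0$ there exist a bounded open convex polytope $\Om\subset\R^n$ and a real function $f\in C_0^\infty(\Om)$ for which the solution $u$ of \eqref{DP} does not belong to $L^q(\Om)$. In particular, none of $u,\nabla u,\dots,\nabla^mu$ is bounded.
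\end{thrm}

From now on $n$ is fixed, and constants may depend on it. The first step is to remove the curved face of $K$.

\begin{lemma}\label{L:poly}
If \eqref{range} holds for the cone $K$, then it also holds, with different $\lambda$ and $U\neq0$, for some convex polyhedral cone contained in $K$.
\end{lemma}

\begin{proof}
Let $\lambda_0$ be the exponent in \eqref{range}. Observe that \eqref{range} forces $n>2m$. Hence $B^2\ge N^2/4>(m-1)^2$, and the pencil \eqref{pencil} is coercive on $H^m_0(K\cap S^{n-1})$ at $\lambda=m-n/2$. Its eigenvalues are therefore isolated. Choose a closed disc $\mathcal B$ centered at $\lambda_0$ which contains no other eigenvalue, and in which the inequalities in \eqref{range} hold.

Let $K_j$ be an increasing sequence of open convex polyhedral cones with union $K$. Take $M_1$ such that $\mathcal P(\lambda)+M_1$ is coercive on $H^m(S^{n-1})$ for $\lambda\in\mathcal B$. Denote by $R(\lambda)$ and $R_j(\lambda)$ the solution operators of the corresponding Dirichlet problems in $K\cap S^{n-1}$ and $K_j\cap S^{n-1}$. By C\'ea's lemma, $R_j(\lambda)\to R(\lambda)$ strongly as operators from $H^{-m}(S^{n-1})$ to $H^m(S^{n-1})$. Since $L^2$ embeds compactly in $H^{-m}$, the convergence holds in the operator norm of $L^2(S^{n-1})$. By equicontinuity it is uniform in $\mathcal B$.

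For large $j$ the operators $I-M_1R_j(\lambda)$ thus have uniformly bounded inverses on $\p\mathcal B$. If they were invertible in all of $\mathcal B$, the maximum principle would give the same bound at $\lambda_0$, and $I-M_1R(\lambda_0)$ would be injective. This is false. Hence the pencil of some $K_j$ has an eigenvalue in $\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We apply Theorem \ref{T:cone} with $\gamma=1/q$, and then Lemma \ref{L:poly}. We obtain a convex polyhedral cone $K_0\subset K$ and a nonzero homogeneous solution $v_0=r^\lambda U$ in $K_0$, with
\[
m-n/2<\Re\lambda<-n/q .
\]
The set $\Om=K_0\cap\{x_1<3\}$ is a bounded convex polytope. We write $B_\rho$ for the ball $\{|x|<\rho\}$.

Let $\mathcal N$ be the closed subspace of $H^m(K_0\cap B_1)$ formed by the solutions of $\Delta^mv=0$ such that $\eta v\in H^m_0(K_0)$ for all $\eta\in C_0^\infty(B_1)$. Let $\mathcal Dv(x)=v(x/2)$. The boundary Caccioppoli inequality reads
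\begin{equation}\label{cacc}
\|\mathcal Dv\|_{\mathcal N}\le C\|v\|_{L^2(K_0\cap B_1)},\qquad v\in\mathcal N,
\end{equation}
so $\mathcal D$ is a compact operator on $\mathcal N$. Since $\Re\lambda>m-n/2$, we have $v_0\in\mathcal N$, and $\mathcal Dv_0=2^{-\lambda}v_0$. Let $\Pi$ be the Riesz projection of $\mathcal D$ associated with the eigenvalue $2^{-\lambda}$.

Take $\chi\in C_0^\infty(B_3)$ with $\chi=1$ in $B_2$. Then $\chi v_0\in H^m_0(\Om)$, and the distribution $(-\Delta)^m(\chi v_0)\in H^{-m}(\Om)$ vanishes in $\Om\cap B_2$. By density and a cutoff, it is the limit in $H^{-m}(\Om)$ of functions in $C_0^\infty(\Om\setminus\overline{B_1})$. The corresponding solutions of \eqref{DP} converge to $v_0$ in $\mathcal N$. As $\Pi v_0\ne0$, one of them satisfies $\Pi u\ne0$. Passing to its real or imaginary part, we may assume that $u$ and $f$ are real.

The vector $2^{k\lambda}\mathcal D^k\Pi u$ is a nonzero polynomial in $k$. Hence, for all large $k$,
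\[
\|\mathcal D^ku\|_{\mathcal N}\ge c\|\mathcal D^k\Pi u\|_{\mathcal N}\ge c'\,2^{-k\Re\lambda}.
\]
If $u$ belonged to $L^q(\Om)$, then \eqref{cacc} and H\"older's inequality would give
\[
\|\mathcal D^ku\|_{\mathcal N}\le C\|\mathcal D^{k-1}u\|_{L^q(K_0\cap B_1)}\le C\,2^{kn/q}\|u\|_{L^q(\Om)}.
\]
The two bounds are incompatible, since $-\Re\lambda>n/q$. Thus $u\notin L^q(\Om)$, and by Poincar\'e's inequality $\nabla^ju\notin L^q(\Om)$ for $1\le j\le m$ as well.
\end{proof}

\section{Application to the Green function and the maximum principle}\label{S:app}

The three properties in the next statement hold in smooth bounded domains for every $m$. Theorem \ref{T:main} shows that smoothness cannot be replaced by convexity in any of them.

\begin{cor}\label{C:app}
Let $m$, $q$, $n$ and $\Om$ be as in Theorem \ref{T:main}. Then the following statements are false.
\begin{itemize}
\item[(i)] The Green function of \eqref{DP} satisfies $|G(x,y)|\le C|x-y|^{2m-n}$.
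\item[(ii)] For every $g\in C^\infty(\R^n)$, the solution of $\Delta^mw=0$, $w-g\in H^m_0(\Om)$, satisfies the Miranda--Agmon inequality
\[
\|\nabla^{m-1}w\|_{L^\infty(\Om)}\le C\sum_{j=0}^{m-1}\|\nabla^jg\|_{L^\infty(\p\Om)}.
\]
\item[(iii)] The operator $(-\Delta)^m:W^{m,q}_0(\Om)\to W^{-m,q}(\Om)$ is onto.
\end{itemize}
\end{cor}

\begin{proof}
Let $u$ and $f$ be as in Theorem \ref{T:main}, and recall that $n>2m$. If (i) held, $u=\int G(\cdot,y)f(y)\,dy$ would be bounded. For (ii), let $g$ be the convolution of $f$ with the fundamental solution of $(-\Delta)^m$. Then $g$ is smooth and $w=g-u$, so $\nabla^{m-1}w$ is unbounded. Finally, $W^{m,q}_0(\Om)\subset H^m_0(\Om)$, so (iii) and the uniqueness in \eqref{DP} would give $u\in L^q(\Om)$.
\end{proof}

\begin{rmrk}
The hypothesis $m\ge4$ entered only through the existence of a point of $\Sigma_m$ with negative real part. For $m=3$, the zero of $F_m$ analogous to those located in Section \ref{S:1d} lies, numerically, near $8.8+9.9\,i$. This is just outside the sector $|\arg z|<\pi/4$, and our construction gives no counterexample. We leave open whether Theorem \ref{T:MM} has an analogue for $\Delta^3$ in every dimension.
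\end{rmrk}

\end{document}
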